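\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\D}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\m}{\mathbf m}
\newcommand{\s}{\mathbf s}
\newcommand{\sig}{\boldsymbol\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Hess}{\mathrm{Hess}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{hypo}[thm]{Hypothesis}

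\title[Metastability for the linearized Boltzmann equation]{Metastability and Eyring--Kramers laws for the linearized Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a gas at low temperature $h$ in a potential with several wells, when collisions conserve mass, momentum and energy. We treat general collision operators with uniform collision frequency and, under a geometric condition, the exact linearization of the hard sphere Boltzmann equation around a Gibbs state. In both cases the masses and energies of the wells follow a finite system of Onsager equations, uniformly for all times. In the first case we also obtain the sharp asymptotics of all the small eigenvalues, which solves a problem posed by Normand. The usual Eyring--Kramers law fails: each barrier gives two rates, with prefactors of order $h^{-2}$ and $h^2$. For hard spheres the constants are explicit.
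\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
A dilute gas moving in a potential $V:\R^d\to\R$ is described by an equation
$$\partial_tF+XF=\mathcal C(F),\qquad X=v\cdot\partial_x-\partial_xV\cdot\partial_v,$$
whose collision term conserves mass, momentum and energy at each point $x$. Let $H=V+v^2/2$. The Gibbs state $\e^{(\mu-H)/h}$ is stationary for every temperature $h>0$ and chemical potential $\mu$. Writing $F=\e^{(\mu-H)/h}(1+f)$ and keeping the linear terms, one gets
\begin{equation}\label{eq}
\partial_tf+P_hf=0,\qquad P_h=X+\varrho_h(x)\,Q,
\end{equation}
where $Q$ is a fixed operator in the variable $w=v/\sqrt h$ whose kernel is spanned by $1,w_1,\dots,w_d,w^2$. We study the limit $h\to0$ in two cases:
$$\textbf{(U)}\quad\varrho_h=1,\qquad\qquad\textbf{(B)}\quad\varrho_h=\e^{(\mu_h-V)/h}\ \text{ with }\ \mu_h\to\mu .$$
Case (U), with uniform collision frequency, contains the linearized BGK equation. Case (B) is what the Boltzmann equation itself gives: there $\mathcal C$ is quadratic, so the collision frequency is proportional to the density.

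When $V$ has several wells, the exchanges between them are exponentially slow, and one looks for their rates with the exact prefactor. Such formulas, called Eyring--Kramers laws, were proved for the Witten Laplacian in \cite{BGK,HKN} and for Fokker--Planck type operators in \cite{HHS,BLM}. For non local collisions, Robbe \cite{Ro} showed that the relaxation model has one small eigenvalue per well. Normand computed the small eigenvalues for a class of pseudo-differential collision operators in \cite{No1}, which is our starting point, and for the relaxation model in \cite{No2}. In all these works the collisions conserve mass only, so they describe particles in a thermostat rather than a gas. The case (U) with all the conservation laws is proposed as a problem at the end of the introduction of \cite{No2}. At fixed temperature, its stationary and periodic solutions and the exponential convergence towards them were obtained in \cite{CDHMMS}. We are not aware of an earlier sharp low temperature result in either case.

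The answer differs from the one in \cite{No1,No2}. Consider hard spheres in $\R^3$, a well with bottom $\m$, and a saddle $\s$ of height $S=V(\s)-V(\m)$ leading to a deeper well. Let $-\omega_\s^2$ be the negative eigenvalue of $\Hess_\s V$. Under the hypotheses below, the well has the two relaxation rates
\begin{equation}\label{hs}
\lambda^\pm\sim\Big(\frac{S^2}{3h^2}\Big)^{\pm1}\,\frac{\omega_\s}{2\pi}\Big(\frac{\det\Hess_\m V}{|\det\Hess_\s V|}\Big)^{1/2}\e^{-S/h}.
\end{equation}
An excess of temperature decays at the rate $\lambda^+$ and an excess of mass at the rate $\lambda^-$. Eyring's transition state rate \cite{Ey} is their geometric mean. The reason is that an escaping particle takes away an energy close to $S\gg h$. This cools the well and almost stops the escape, which then goes on only as fast as heat comes back over the barrier.

These mechanisms are familiar in physics, from the escape of atmospheres \cite{Je} and from evaporative cooling \cite{KvD}. Finite Onsager systems for two reservoirs of gas are used in \cite{GKG,Br}, where each reservoir is assumed to stay in equilibrium. Here such a system is derived from the kinetic equation.

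The approach of \cite{No1,No2} meets several obstacles. The semigroup does not preserve positivity. The harmonic approximation of a well has undamped oscillations. In case (B), the gas is a fluid in the wells and is almost collisionless at the saddles. We therefore reverse the usual order. We first compute the evolution, by testing the equation against quasimodes of $P_h^*$ whose errors are controlled by the entropy dissipation, and we then read the spectrum from the semigroup.

Several ingredients are borrowed. A related use of test functions appears in \cite{ET} for a reversible diffusion. Our hypocoercive estimates use the macroscopic equations of \cite{CDHMMS}, compactness on unit time intervals as in \cite{Guo}, and negative norms in space-time as in \cite{AAMN}. The velocity reversal symmetry is used as in \cite{HHS}.

\subsection{Setting and main results}
Let $d\geq1$ and let $\gamma$ denote the standard Gaussian measure on $\R^d_w$ as well as its density. We work in
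$$\cH=L^2(\cM),\qquad\D\cM=\e^{-V/h}\,\D x\,\D\gamma(w),$$
with norm $\|\cdot\|$. Up to conjugation by the square root of the Gibbs state, the normalization of \cite{No1,No2} corresponds to $hP_h$. Let $\Pi$ be the orthogonal projection of $L^2(\gamma)$ on $\mathrm{Span}(1,w_1,\dots,w_d,w^2)$. A function $U$ is \emph{macroscopic} if $\Pi U=U$.

\begin{hypo}\label{hQ}
The operator $Q$ is real and self-adjoint on $L^2(\gamma)$ and commutes with the orthogonal group. Moreover:
\begin{enumerate}[label=\alph*)]
\item $Q\Pi=0$ and $Q\geq\frac1C(1-\Pi)$.
\item Its form domain $\cV$ contains the polynomials and $\mathcal C_c^\infty$. For $\theta\in\mathcal C_c^\infty(\R^d)$, the maps $g\mapsto\theta(\eps\,\cdot)g$ and $g\mapsto\eps^{-d}\theta(\cdot/\eps)*g$ are bounded on $\gamma^{1/2}\cV$, uniformly in $\eps\in(0,1]$.
\end{enumerate}
\end{hypo}

Item b) is automatic for bounded operators such as $Q=1-\Pi$, the one named in \cite{No2}. It also holds when $\gamma^{1/2}\cV$ is the Sobolev space of a temperate weight on $T^*\R^d$, since the two maps have symbols bounded with all their derivatives. This covers the linearized Boltzmann operators of hard spheres and cutoff hard potentials \cite{Gr}, and those without cutoff that have a spectral gap \cite{GS,AHL}.

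\begin{hypo}\label{hV}
$V$ is a smooth Morse function, bounded from below, with bounded Hessian and at least two local minima, and $|\partial_xV|\geq1/C$ outside a compact set.
\end{hypo}

Then $V\geq|x|/C-C$, as one sees by following the gradient flow. We put the origin at a critical point. Let $\mathfrak g$ be the space of skew-symmetric matrices $A$ such that $Ax\cdot\partial_xV\equiv0$; generically $\mathfrak g=\{0\}$. The space
$$\cK=\{\alpha+\beta H+Ax\cdot v\,;\ \alpha,\beta\in\R,\ A\in\mathfrak g\}$$
consists of stationary solutions of \eqref{eq}. They correspond to mass, energy and angular momentum. The next assumption says that no well carries another undamped mode.

\begin{hypo}\label{hR}
Let $I$ be an open interval and $\Omega$ a connected open set containing a local minimum of $V$. Every macroscopic solution of $(\partial_t+X)U=0$ with coefficients in $L^2(I\times\Omega)$ belongs to $\cK$.
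\end{hypo}

We say that $V$ has a \emph{harmonic direction} if $\Hess_xV\,e=\omega^2e$ for all $x$, with fixed $e\neq0$ and $\omega$. In that case \eqref{eq} has periodic solutions and there is no return to equilibrium \cite{CDHMMS}. The following Lemma is proved in Appendix \ref{appR}.

\begin{lem}\label{rigid}
Hypothesis \ref{hR} holds for every real analytic $V$ that satisfies Hypothesis \ref{hV} and has no harmonic direction. For smooth $V$, it holds as soon as the $5$-jets at the local minima lie in a certain open dense set.
\end{lem}

A critical point $\s$ of index $1$ is \emph{separating} if it lies in the closure of two distinct connected components $E_\pm(\s)$ of $\{V<V(\s)\}$. We then choose a global minimum $\m_\pm(\s)$ of $V$ on $E_\pm(\s)$. The unstable manifold of $(\s,0)$ for the flow $\Phi_t$ of $X$ is a curve. Its two branches are the \emph{separatrices} of $\s$.

We define open sets $\Omega_1,\dots,\Omega_n$, called \emph{reservoirs}. In case (U) they are the balls of a small fixed radius $r$ around the local minima. In case (B) they are the connected components of $\{V<\mu\}$, the region where the gas is dense. A \emph{gate} is a separating saddle lying outside the reservoirs.

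\begin{hypo}[case (B) only]\label{hB}\leavevmode
\begin{enumerate}[label=\alph*)]
\item $Q=\nu(w)-K$, where $\nu$ is smooth, $1/C\leq\nu\leq C\langle w\rangle$ and $K$ is compact.
\item $\mu$ is a regular value of $V$. The set $\{V<\mu\}$ contains all the local minima and is not connected.
\item Both separatrices of each gate enter $\{V<\mu\}$.
\end{enumerate}
\end{hypo}

Item a) is Grad's decomposition \cite{Gr}, valid for hard spheres and cutoff hard potentials. Item c) is a geometric control condition in the spirit of \cite{BS,HL}, but it concerns finitely many trajectories. For any potential with two local minima, b) and c) hold when $\mu$ is below the barrier and close enough to it. If $V=V_1(x_1)+V_2(x_2,\dots,x_d)$ and $V_2$ has a single critical point, then c) follows from b).

We now describe the reduced model. A state is a family $k=(k_1,\dots,k_n)\in\cK^n$, that is, one equilibrium per reservoir. We write $k_\m=k_j$ when the local minimum $\m$ lies in $\Omega_j$. Set
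$$Jk=\sum_j\1_{\Omega_j}(x)\,k_j$$
and give $\cK^n$ the scalar product for which $J:\cK^n\to\cH$ is an isometry. Thus $J^*f$ is the state that has the same mass, energy and angular momentum as $f$ in each reservoir.

Near a critical point $\s$ we use the variables $y=(x-\s)/\sqrt h$ and $w$, in an orthonormal eigenbasis of $\Hess_\s V$. If $\s$ is not a minimum, the first eigenvalue is taken negative and is written $-\omega_\s^2$. If $\s$ is separating, $y_1>0$ points towards $E_+(\s)$. We set
\begin{gather*}
V_\s=\tfrac12\Hess_\s V\,y\cdot y,\qquad H_\s=V_\s+\tfrac12w^2,\qquad X_\s=w\cdot\partial_y-\partial_yV_\s\cdot\partial_w,\\
\cM_\s=(2\pi)^{-d}|\det\Hess_\s V|^{1/2}\e^{-H_\s},\qquad Z_\s=(2\pi h)^{d/2}|\det\Hess_\s V|^{-1/2}\e^{-V(\s)/h},
\end{gather*}
so that $Z_\s^{-1}\D\cM$ converges to $\cM_\s\,\D y\,\D w$ locally in $y$. Expanding $Ax\cdot\partial_xV=0$ at $\s$ shows that each $A\in\mathfrak g$ satisfies $A\s=0$ and commutes with $\Hess_\s V$. At a gate, $A$ therefore kills the first basis vector. Let $\cK_\s=\{\alpha+\beta H_\s+Ay\cdot w\}\subset\mathrm{Ker}\,X_\s$. The \emph{jump} of $k$ at a gate $\s$ is
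$$\Delta_\s k=\alpha+\beta H_\s+Ay\cdot w\quad\text{when}\quad k_{\m_+(\s)}-k_{\m_-(\s)}=\alpha+\beta\,\frac{H-V(\s)}h+\frac{Ax\cdot v}h .$$

\begin{defi}\label{defL}
The Onsager form of a gate $\s$ is the following quadratic form on $\cK_\s$. In case \emph{(B)},
$$L_\s(\kappa)=\int_{\{y_1=0,\ w_1>0\}}\kappa^2\,w_1\,\cM_\s\,\D y_2\cdots\D y_d\,\D w .$$
In case \emph{(U)}, $L_\s(\kappa)=\|Q^{1/2}U\|^2_{L^2(\cM_\s)}$, where $U$ is the unique solution of
$$(X_\s+Q)U=0,\qquad(1+Q)^{1/2}\big(U-\1_{\{y_1>0\}}\kappa\big)\in L^2(\cM_\s).$$
In both cases $\cL_h$ is the symmetric operator on $\cK^n$ given by
$$\langle\cL_hl,k\rangle=\cD(l,k):=\sum_{\s\ \mathrm{gate}}Z_\s\,L_\s(\Delta_\s l,\Delta_\s k).$$
Its eigenvalues are $0=\lambda_1\leq\dots\leq\lambda_N$, where $N=n\dim\cK$.
\end{defi}

The form $L_\s$ does not depend on $h$. It is positive definite, and $\mathrm{Span}(1,H_\s)$ is $L_\s$-orthogonal to the functions $Ay\cdot w$. This is clear in case (B). In case (U) it is proved in Proposition \ref{local}, together with the existence and uniqueness of $U$.

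From now on we assume Hypotheses \ref{hQ}, \ref{hV} and \ref{hR}, and also Hypothesis \ref{hB} in case (B). Our main result needs no genericity condition on the critical values of $V$.

\begin{thm}\label{main}
In both cases \emph{(U)} and \emph{(B)},
$$\lim_{h\to0}\ \sup_{t\geq0}\Big(\big\|J^*\e^{-tP_h}-\e^{-t\cL_h}J^*\big\|+\big\|\e^{-tP_h}J-J\e^{-t\cL_h}\big\|\Big)=0 .$$
\end{thm}

The first term says that, for every initial datum, the contents of the reservoirs follow $\dot k=-\cL_hk$ on all time scales at once. The second says that a gas initially at equilibrium in each reservoir remains so. In case (U) we also get the small spectrum.

\begin{thm}\label{spec}
In case \emph{(U)}, let $\delta>0$ be small enough. For small $h$, the spectrum of $P_h$ in $\{\mathrm{Re}\,z\leq\e^{-\delta/h}\}$ consists of exactly $N$ eigenvalues, counted with algebraic multiplicity. Ordered by modulus, they satisfy $z_i=(1+o(1))\lambda_i$. Moreover,
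\begin{equation}\label{full}
\lim_{h\to0}\ \sup_{t\geq\e^{\delta/h}}\big\|\e^{-tP_h}-J\e^{-t\cL_h}J^*\big\|=0 .
\end{equation}
\end{thm}

For generic critical values the $\lambda_i$ can be written down. Define the mass conductance of a gate and its heat conductance at zero mass flux by
$$G_\s=L_\s(1),\qquad\Theta_\s=\min_{\alpha\in\R}L_\s(H_\s-\alpha).$$

\begin{thm}\label{EK}
Suppose that the local minima have distinct heights, and so do the gates. For a gate $\s$, let $\m$ be the higher of $\m_\pm(\s)$ and set
$$S=V(\s)-V(\m),\qquad r_\s=\Big(\frac{\det\Hess_\m V}{|\det\Hess_\s V|}\Big)^{1/2}\e^{-S/h}.$$
There are $n-1$ gates, and the non zero eigenvalues of $\cL_h$ are the following. Each gate gives two eigenvalues
$$\lambda^+_\s\sim G_\s\,\frac{S^2}{d\,h^2}\,r_\s,\qquad\lambda^-_\s\sim\Theta_\s\,\frac{h^2}{S^2}\,r_\s,$$
and $\dim\mathfrak g$ eigenvalues equivalent to $c\,r_\s$, where $c$ runs through the eigenvalues of $A\mapsto L_\s(Ay\cdot w)$ relative to $A\mapsto\mathrm{tr}\big(A(\Hess_\m V)^{-1}A^t\big)$. In case \emph{(B)},
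$$G_\s=\frac{\omega_\s}{2\pi},\qquad\Theta_\s=\frac{d\,\omega_\s}{2\pi}.$$
\end{thm}

For $d=3$ the last statement gives \eqref{hs}. We turn to the consequences for large times. Let $\mathbb P$ be the orthogonal projection of $\cH$ on $\cK$, and $\lambda^*$ the smallest non zero eigenvalue of $\cL_h$.

\begin{cor}\label{ral}
In case \emph{(U)}, for $\eps\in(0,1)$, $h$ small enough and all $t\geq0$,
$$\e^{-(1+\eps)\lambda^*t}\leq\|\e^{-tP_h}-\mathbb P\|\leq(1+\eps)\,\e^{-(1-\eps)\lambda^*t}.$$
\end{cor}

\begin{cor}\label{meta}
Let $1\leq i<N$ and let $t=t(h)$ satisfy $\lambda_it\to0$ and $\lambda_{i+1}t\to\infty$. Let $\pi_i$ be the spectral projection of $\cL_h$ for $\lambda_1,\dots,\lambda_i$. Then $J^*\e^{-tP_h}=\pi_iJ^*+o(1)$. In case \emph{(U)} one even has $\e^{-tP_h}=J\pi_iJ^*+o(1)$.
\end{cor}

In particular, a double well without symmetry has a metastable plateau for $1/\lambda_\s^+\ll t\ll1/\lambda^-_\s$, which has no counterpart when only mass is conserved.

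Our results concern the linearized equation and give the leading term of each rate. In case (B) the collision frequency is not bounded from below, and we make no claim on the spectrum of $P_h$.

Section \ref{srough} contains the hypocoercive estimates. The quasimodes are introduced in Section \ref{squasi} and constructed in Section \ref{sgates}. The three theorems are proved in Section \ref{svp} and the corollaries in Section \ref{sral}.

\section{Rough description of the solutions}\label{srough}

Constants do not depend on $h$, which is always small. Functions are real, except when a Fourier transform or a spectrum is involved. We write $|\cdot|_\gamma$ for the norm of $L^2(\gamma)$, $q$ for the form of $Q$, and
$$f^\perp=(1-\Pi)f,\qquad Rf(x,v)=f(x,-v),\qquad\cE(f,g)=\int\varrho_h\,q(f,g)\,\e^{-V/h}\D x .$$
The letter $I$ denotes a time interval of length $1$.

\subsection{The operator and its adjoint}
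Let $\cH^+=L^2(\e^{-V/h}\D x;\cV)$, let $\cH^-$ be its dual, and let $\cW=\{f\in\cH^+\,;\,Xf\in\cH^-\}$. The same spaces built on $\cM_\s$ and $X_\s$ carry an index $\s$.

\begin{lem}\label{dense}
$\mathcal C^\infty_c(\R^{2d})$ is dense in $\cH^+$ and in $\cW$. Hence $\langle Xf,g\rangle=-\langle f,Xg\rangle$ on $\cW$. The same holds for $\cH_\s^+$ and $\cW_\s$.
\end{lem}

\begin{proof}
Conjugate by the square root of the weight, which commutes with $X$. Let $S_\eps$ be a mollifier at scale $\eps$ followed by a cut-off at distance $1/\eps$, both of product form in $(x,w)$. By Hypothesis \ref{hQ} b) and duality, $S_\eps$ is uniformly bounded on $\cH^\pm$. The coefficients of $X$ are globally Lipschitz, so $[X,S_\eps]$ is uniformly bounded on $\cH$ by Friedrichs' lemma. Thus, for $f$ in $\cH^+$ or in $\cW$, the family $S_\eps f$ is bounded in that space and converges to $f$ in $\cH$. It therefore converges weakly in that space, which gives the density.
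\end{proof}

In case (U) we set $D(P_h)=\{f\in\cW\,;\,Xf+Qf\in\cH\}$. The operator $P_h$ is accretive by Lemma \ref{dense}. For $\varphi\in\mathcal C_c^\infty$ we have $\|\varphi\|_{\cH^+}\leq\|(1-X+Q)\varphi\|_{\cH^-}$, so the Hahn--Banach theorem shows that $1+P_h$ is onto.

In case (B), $X+\varrho_h\nu$ generates an explicit semigroup which preserves $\mathcal C_c^\infty$, and $\varrho_hK$ is bounded. So the closure of $P_h$ from $\mathcal C_c^\infty$ is maximal accretive.

In both cases $RP_hR\subset P_h^*$, with equality by maximality, and $\langle P_hf,f\rangle=\cE(f)$ on $D(P_h)$. By a \emph{solution} we mean $f(t)=\e^{-tP_h}f_0$ with $f_0\in D(P_h)$. It satisfies
\begin{equation}\label{diss}
\|f(t)\|\leq\|f_0\|,\qquad\int_0^\infty\cE(f(t))\,\D t\leq\|f_0\|^2 .
\end{equation}
Let $\Pi_3$ be the orthogonal projection of $L^2(\gamma)$ on the polynomials of degree at most $3$. The operators $\Pi_3w_i$ and $\Pi_3\partial_{w_i}$ are bounded. Testing \eqref{eq} against polynomials gives, in the sense of distributions in $(t,x)$,
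\begin{equation}\label{mom}
\Pi_3(\partial_t+X)f=-\varrho_h\Pi_3Qf,\qquad|\Pi_3Qf|_\gamma^2+|f^\perp|_\gamma^2\leq Cq(f).
\end{equation}

\subsection{Hypocoercivity}
We use the inequality of Ne\v cas \cite{Ne} (see also \cite{AG}): on a bounded Lipschitz domain, for each integer $p$ and $u\in H^p$,
\begin{equation}\label{necas}
\|u\|_{H^p}\leq C\big(\|\nabla u\|_{H^{p-1}}+\|u\|_{H^{p-1}}\big).
\end{equation}
The Sobolev norm of a polynomial in the velocity means that of its coefficients.

\begin{lem}\label{ell}
Let $\Omega$ be a smooth bounded connected open set. For macroscopic $U\in L^2(I\times\Omega)$,
$$\|U\|_{L^2}\leq C\big(\|(\partial_t+v\cdot\partial_x)U\|_{H^{-1}}+\|U\|_{H^{-1}}\big).$$
\end{lem}

\begin{proof}
Write $U=a+b\cdot v+cv^2$ and $b_{ij}=(\partial_ib_j+\partial_jb_i)/2$. The coefficients of $(\partial_t+v\cdot\partial_x)U$ are
$$\partial_xc,\qquad b_{ij}+\delta_{ij}\partial_tc,\qquad\partial_tb+\partial_xa,\qquad\partial_ta .$$
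We compute modulo derivatives of these expressions. From $\partial_i\partial_jb_l=\partial_ib_{jl}+\partial_jb_{il}-\partial_lb_{ij}$ and $\partial_xc\equiv0$ we get $\partial_x^2b\equiv0$. Also $\partial_t^2b\equiv-\partial_x\partial_ta\equiv0$. So all third derivatives of $b$ are $\equiv0$. Next, $\partial_t^3c\equiv-\partial_t^2b_{11}\equiv0$ and $\partial_x^3a\equiv-\partial_t\partial_x^2b\equiv0$. Hence each third derivative of $(a,b,c)$ is a linear combination of second derivatives of the coefficients above. It remains to apply \eqref{necas} on $I\times\Omega$ with $p=0,-1,-2$.
\end{proof}

The next estimate will be used in the reservoirs. It carries no weight in $x$, which is what makes it useful in case (B).

\begin{lem}\label{res}
Suppose moreover that $\Omega$ contains a local minimum of $V$. For each solution $f$ and each $I$ there is $\kappa\in\cK$ such that
$$\int_I\int_\Omega|f-\kappa|_\gamma^2\,\D x\,\D t\leq h^{-C}\int_I\int_\Omega(1+\varrho_h^2)\,q(f)\,\D x\,\D t .$$
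\end{lem}

\begin{proof}
In Lemma \ref{ell} we may replace $v\cdot\partial_x$ by $X$, as the difference is of order zero on the coefficients. The embedding $L^2\subset H^{-1}$ is compact, and the kernel of $\partial_t+X$ on macroscopic functions is $\cK$ by Hypothesis \ref{hR}. The usual contradiction argument gives
$$\mathrm{dist}_{L^2}(U,\cK)\leq C\|(\partial_t+X)U\|_{H^{-1}},$$
an inequality in which $h$ does not appear. We apply it to $U=\Pi f$. By \eqref{mom},
$$(\partial_t+X)\Pi f=-\Pi_3(\partial_t+X)f^\perp-\varrho_h\Pi_3Qf .$$
Passing between coefficients in $v$ and in $w$ costs a power of $h$, so the bound in \eqref{mom} gives the result.
\end{proof}

Outside the reservoirs we cannot afford to lose powers of $h$. There we use the rescaled operator
$$\cT=\partial_t+w\cdot(\partial_y+Y_1(y))-Y_0(y)\cdot\partial_w ,$$
where $Y_0,Y_1$ are smooth vector fields. In the next Lemma, norms are taken for $\D t\,\D y\,\D\gamma$ on $I\times\R^{2d}$.

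\begin{lem}\label{far}
\begin{enumerate}[label=\roman*)]
\item Suppose that $Y_0,Y_1$ are $C_0$-Lipschitz and that $|Y_0|\leq4|Y_1|$. There is $C=C(C_0)$ such that, for $M\geq C$ and $u\in L^2$,
$$\|u\|\leq C\big(\|u^\perp\|+M^{-1}\|\Pi_3\cT u\|+\|\1_{\{|Y_1|\leq2M\}}u\|\big).$$
\item Consider a sequence of operators $\cT$ whose coefficients are locally uniformly bounded, and a bounded sequence of functions $u$ with $u^\perp\to0$ and $\Pi_3\cT u$ bounded. Then a subsequence converges in $L^2(I\times B\times\R^d)$ for every ball $B$.
\end{enumerate}
\end{lem}

\begin{proof}
ii) The function $(\partial_t+w\cdot\partial_y)\Pi u$ is the sum of a term bounded in $L^2(I\times B)$ and of $-\Pi_3(\partial_t+w\cdot\partial_y)u^\perp$, which tends to $0$ in $H^{-1}$. So a subsequence of it, and of $\Pi u$, converges in $H^{-1}$. We conclude by applying Lemma \ref{ell} to differences.

i) Let $T=\partial_t+w\cdot\zeta-Y\cdot\partial_w$, with constant $\zeta\in\C^d$ and $Y\in\R^d$ such that $|\zeta|=1$ and $|Y|\leq4$. If $U\neq0$ is macroscopic, the part of highest degree of $TU$ is $w\cdot\zeta$ times that of $U$, so $TU\neq0$. By \eqref{necas} on $I$ and compactness, including in $(\zeta,Y)$, we get $\|U\|_{L^2(I)}\leq C\|TU\|_{H^{-1}(I)}$ with a uniform constant. For a function $u(t,w)$ we take $U=\Pi u$ and obtain $\|u\|\leq C(\|u^\perp\|+\|\Pi_3Tu\|)$. If now $|\zeta|\geq1$ and $|Y|\leq4|\zeta|$, we cover $I$ by subintervals of length $1/|\zeta|$, overlapping at most twice, and rescale time. This gives
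\begin{equation}\label{frozen}
\|u\|\leq C\big(\|u^\perp\|+|\zeta|^{-1}\|\Pi_3Tu\|\big).
\end{equation}
Take a partition $\sum\theta_i^2=1$ of $\R^d_y$ by translates $\theta_i=\theta(\cdot-y_i)$ of one cut-off function. Let $\cT_i$ be $\cT$ with coefficients frozen at $y_i$. Then
$$\|\Pi_3\cT_i(\theta_iu)-\theta_i\Pi_3\cT u\|\leq C\|\1_{\mathrm{supp}\,\theta_i}u\| .$$
If $|Y_1(y_i)|\geq M$, we apply \eqref{frozen} to the Fourier transform of $\theta_iu$, with $\zeta=\mathrm i\xi+Y_1(y_i)$. The other $\theta_i$ are supported in $\{|Y_1|\leq2M\}$. Summing the squares gives the claim up to a term $CM^{-1}\|u\|$, which is absorbed.
\end{proof}

We fix $\vartheta\in\mathcal C^\infty(\R,[0,1])$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

\begin{lem}\label{liou}
Let $\s$ be a critical point which is not a minimum, and let $\kappa\in\cK_\s$. Suppose that $U$ is macroscopic, that $(\partial_t+X_\s)U=0$ on $I\times\R^{2d}$, and that $U-\vartheta(y_1)\kappa\in L^2(\D t\,\cM_\s)$. Then $U=\kappa=0$.
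\end{lem}

\begin{proof}
By \eqref{class} applied to $V_\s$, the function $U$ is a polynomial in $(y,w)$ for almost every $t$. Each half-space $\{\pm y_1>1\}$ contains the unbounded part of an open cone on which $V_\s\leq0$. So no polynomial other than $0$ is square integrable there for $\cM_\s$. The left half-space gives $U=0$, and the right one then gives $\kappa=0$.
\end{proof}

\section{Accurate quasimodes}\label{squasi}

\subsection{General form}
Let $\sig(x,x')$ be the infimum of $\max V$ over the paths from $x$ to $x'$. We say that $x$ \emph{descends} to a local minimum $\m$ if $x=\m$, or if $x$ lies in the closure of a connected component of $\{V<V(x)\}$ containing $\m$. In that case $\sig(x,\m)=V(x)$. By the Morse Lemma, a point $x$ which is not a separating saddle lies in the closure of at most one component of $\{V<V(x)\}$ (see \cite[Section 3.1]{No1}). This has two consequences.
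\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If such a point descends to two minima $\m\neq\m'$, then $\sig(\m,\m')<V(x)$.
\item\label{T2} For $\m\neq\m'$, the number $\sig(\m,\m')$ is a critical value. Moreover $\m$ and $\m'$ are joined by a chain of edges $\{\m_-(\s),\m_+(\s)\}$, with $\s$ separating and $V(\s)\leq\sig(\m,\m')$.
\end{enumerate}
To see \ref{T2}, put $\sigma=\sig(\m,\m')$. The two minima lie in different components of $\{V<\sigma\}$ but in the same component of $\{V\leq\sigma\}$. The latter is a finite union of closures of components of $\{V<\sigma\}$, which meet only at separating saddles. Two minima in one such component have $\sig<\sigma$, and we conclude by induction on $\sigma$.

\begin{lem}\label{cut}
For $r$ small enough there are smooth functions $\chi_\m(x)\geq0$, indexed by the local minima, such that $\sum\chi_\m=1$, $|\partial_x\chi_\m|\leq Ch^{-1/2}$, $Ax\cdot\partial_x\chi_\m=0$ for $A\in\mathfrak g$, and:
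\begin{enumerate}[label=\alph*)]
\item If $\s$ is separating, then $\chi_{\m_+(\s)}=1-\chi_{\m_-(\s)}=\vartheta(y_1)$ on $B(\s,r)$.
\item Outside these balls, $\mathrm{supp}\,\chi_\m$ lies in a closed set $\Gamma_\m$, independent of $h$, whose points descend to $\m$. If $\m\neq\m'$, then $V\geq\sig(\m,\m')+1/C$ on $\Gamma_\m\cap\Gamma_{\m'}$.
\item $\sig(x,\m)\leq V(x)+Ch$ on $\mathrm{supp}\,\chi_\m$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $x_0$ is not a separating saddle. We claim that all points $x$ near $x_0$ descend to one and the same minimum. This is clear if $x_0$ is a minimum. If $x_0$ is regular, $V$ decreases along the segment $[x,x-\tau\partial_xV(x_0)]$ for a small fixed $\tau$. Otherwise the Hessian is negative in some direction $e$, and by concavity $V$ decreases along one of the segments $[x,x\pm\tau e]$. In both cases the endpoints stay in a compact subset of the only component of $\{V<V(x_0)\}$ adjacent to $x_0$. They are joined to a minimum of this component below a fixed level less than $V(x_0)$, and the claim follows.

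Near a separating saddle $\s$, the same segments show that $x$ descends to $\m_\pm(\s)$ whenever $\pm y_1\geq-|y|/C$. Indeed, if $V(x)>V(\s)$, both minima lie in the same component of $\{V<V(x)\}$. If $V(x)\leq V(\s)$ and $x\neq\s$, then $|y_1|>|y|/C$ and $\partial_1V(x)$ has the sign of $-y_1$. Finally, a point lying above all critical values descends to every minimum.

Extract a finite cover of $\R^d$ by such open sets, in which each separating saddle belongs to its own set only. Take a subordinate partition of unity. Give each of its functions to the corresponding minimum, except the function $\theta_\s$ of a separating saddle: give $\theta_\s\vartheta(y_1)$ to $\m_+(\s)$ and $\theta_\s(1-\vartheta(y_1))$ to $\m_-(\s)$. Let $\chi_\m$ be the sum of the functions given to $\m$.

Item a) holds for small $r$. On $\mathrm{supp}\,\theta_\s\setminus B(\s,r)$ the inequality $\pm y_1\geq-1$ implies $\pm y_1\geq-|y|/C$, which gives the sets $\Gamma_\m$. They contain no separating saddle, so the bound in b) follows from \ref{T1}, since $V$ is proper. For c), the only points of $\mathrm{supp}\,\chi_\m$ that may fail to descend to $\m$ are within $C\sqrt h$ of a saddle which does.

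It remains to average over the compact connected group of rotations with Lie algebra $\mathfrak g$. This group preserves $V$ and fixes the critical points and the coordinates $y_1$ at the saddles. So a), b) and c) persist when $\Gamma_\m$ is replaced by its orbit.
\end{proof}

We take $r$ so small that $V$ oscillates on the balls $B(\s,r)$ much less than the gaps between distinct critical values and, in case (B), than their distances to $\mu$. Fix norms $|\cdot|_\cK$ on $\cK$ and on $\cK_\s$, independent of $h$. For $k\in\cK^n$ and a gate $\s$, set
\begin{gather*}
f_k=\sum_\m\chi_\m k_\m,\qquad[k]^2=\sum_{\s\ \mathrm{gate}}Z_\s|\Delta_\s k|_\cK^2,\\
g_{\s,k}=\1_{B(\s,r)}\,\vartheta'(y_1)\,w_1\,\big(k_{\m_+(\s)}-k_{\m_-(\s)}\big).
\end{gather*}
Then $Qf_k=0$. A point of a reservoir descends only to minima of that reservoir, so $f_k=k_j$ over $\Omega_j$. On the support of $g_{\s,k}$ we have $|y_1|\leq1$, hence
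\begin{equation}\label{dom}
(V-V(\s))/h\geq|y|^2/C-C .
\end{equation}
This bound justifies all the uses of dominated convergence near the gates.

\begin{lem}\label{crude}
For $k,l\in\cK^n$ and local minima $\m,\m'$,
\begin{gather}
\e^{-\sig(\m,\m')/h}|k_\m-k_{\m'}|_\cK^2\leq h^{-C}[k]^2,\label{chain}\\
[k]+\|f_k-Jk\|\leq\e^{-1/Ch}\|k\|,\label{small}\\
\Big\|Xf_k-\sum_\s g_{\s,k}\Big\|\leq\e^{-1/Ch}[k],\qquad\|Xf_k\|\leq C[k],\qquad\langle Xf_l,f_k\rangle=0 .\label{Xf}
\end{gather}
\end{lem}

\begin{proof}
For $\m\in\Omega_j$ and $\kappa\in\cK$, Laplace's method gives
\begin{equation}\label{lap}
h^C\e^{-V(\m)/h}|\kappa|_\cK^2\leq\|\1_{\Omega_j}\kappa\|^2\leq C\e^{-\min_{\Omega_j}V/h}|\kappa|_\cK^2 .
\end{equation}
Since $\e^{-H/h}\leq\e^{-\sigma/h}\e^{\sigma-H}$ on $\{H\geq\sigma\}$, we also have, for bounded $\sigma$,
\begin{equation}\label{tail}
\int_{\{H\geq\sigma\}}\langle(x,w)\rangle^p\,\D\cM\leq h^{-C_p}\e^{-\sigma/h}.
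\end{equation}
Estimate \eqref{chain} follows from \ref{T2}, because $k_{\m_+(\s)}=k_{\m_-(\s)}$ when $\s$ is not a gate. Estimate \eqref{small} follows from \eqref{lap} and \eqref{tail}, because $V(\s)>V(\m_\pm(\s))$ and because $V\geq V(\m)+1/C$ on the part of $\mathrm{supp}\,\chi_\m$ outside the reservoirs.

Over the ball around a separating saddle, $Xf_k$ equals $g_{\s,k}$ if $\s$ is a gate and $0$ otherwise. At any other point $x$, choose $\m'$ with $x\in\Gamma_{\m'}$ and write
$$Xf_k=\sum_\m(v\cdot\partial_x\chi_\m)(k_\m-k_{\m'}).$$
Lemma \ref{cut} b), \eqref{chain} and \eqref{tail} give the first bound in \eqref{Xf}, and \eqref{dom} gives the second. Finally, the part of $l_\m k_{\m'}$ which is odd in $v$ is a sum of terms $\phi(H)\,Ax\cdot v$ with $A\in\mathfrak g$. The integral in $v$ of such a term against $v\cdot\partial_x\chi_\m$ is proportional to $Ax\cdot\partial_x\chi_\m=0$.
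\end{proof}

\subsection{Action of the operator}
The quasimodes are corrections of the functions $f_k$. The following statement is the same in both cases and is proved in Section \ref{sgates}.

\begin{prop}\label{quasi}
Let $\eps>0$. For $h$ small enough there is a linear map $k\mapsto u_k$ from $\cK^n$ to $\cH$ such that, with $\widetilde\cD(l,k)=\langle Xf_l,u_k\rangle$:
\begin{enumerate}[label=\roman*)]
\item $\|u_k-Jk\|\leq\eps\|k\|$.
\item $|\widetilde\cD(l,k)-\cD(l,k)|\leq\eps[l][k]$.
\item For each solution $f$ there is a function $e$ with $\|e\|_{L^2(\R_+)}\leq\eps\|f_0\|$ such that, for all $k$,
$$\big|\langle P_hf(t),u_k\rangle-\widetilde\cD(J^*f(t),k)\big|\leq e(t)\,[k].$$
\end{enumerate}
\end{prop}

\section{Equations at the gates}\label{sgates}

\subsection{Solving in case (U)}
We start with the problem of Definition \ref{defL}. For a gate $\s$ and $\kappa\in\cK_\s$, put
$$P_\s^\pm=\pm X_\s+Q,\qquad g_\kappa=X_\s\big(\vartheta(y_1)\kappa\big)=\vartheta'(y_1)\,w_1\,\kappa\in L^2(\cM_\s).$$

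\begin{prop}\label{local}
The operators $P_\s^\pm:\cW_\s\to\cH_\s^-$ are isomorphisms. The form $L_\s$ is well defined and positive definite, $\mathrm{Span}(1,H_\s)$ is $L_\s$-orthogonal to the functions $Ay\cdot w$, and
\begin{equation}\label{Lform}
L_\s(\kappa',\kappa)=\big\langle g_{\kappa'},(P_\s^-)^{-1}g_\kappa\big\rangle_{L^2(\cM_\s)} .
\end{equation}
\end{prop}

\begin{proof}
In this proof all norms refer to $\cM_\s$. We claim that
\begin{equation}\label{poinc}
\|f\|\leq C\big(\|f^\perp\|+\|X_\s f\|_{\cH_\s^-}\big),\qquad f\in\cW_\s .
\end{equation}
If not, take a sequence with $\|f\|=1$ along which the right-hand side tends to $0$. Lemma \ref{far} applies to the time independent functions $u=\e^{-V_\s/2}f$, with $Y_0=2Y_1=\partial_yV_\s$. By ii), a subsequence of $f$ converges locally to a macroscopic solution of $X_\s U=0$ in $L^2(\cM_\s)$. This limit is zero by Lemma \ref{liou}. The set $\{|Y_1|\leq2M\}$ is bounded, so i) gives $\|f\|\to0$, a contradiction.

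By Lemma \ref{dense},
$$\|f^\perp\|^2+\|Qf\|^2_{\cH_\s^-}\leq C\|Q^{1/2}f\|^2=C\langle P_\s^\pm f,f\rangle .$$
With \eqref{poinc}, this gives $\|f\|_{\cW_\s}\leq C\|P_\s^\pm f\|_{\cH_\s^-}$. So both operators are injective with closed range. An element of $\cH_\s^+$ which annihilates the range of $P_\s^\pm$ solves $P_\s^\mp f=0$. It then lies in $\cW_\s$ and vanishes. This proves the first statement.

The unique solution in Definition \ref{defL} is thus $U=\vartheta(y_1)\kappa-(P_\s^+)^{-1}g_\kappa$. Hence $L_\s(\kappa)=b(\kappa,\kappa)$, where $b$ is the right-hand side of \eqref{Lform}. If $L_\s(\kappa)=0$, then $U$ is macroscopic and $\kappa=0$ by Lemma \ref{liou}.

From $RP_\s^+R=P_\s^-$ and $Rg_\kappa=-g_{R\kappa}$ we get $b(\kappa',\kappa)=b(R\kappa,R\kappa')$. So $b$ is symmetric on $\mathrm{Span}(1,H_\s)$ and on $\{Ay\cdot w\}$. If $\kappa\in\mathrm{Span}(1,H_\s)$, then $(P_\s^-)^{-1}g_\kappa$ is invariant under each reflection $(y_i,w_i)\mapsto(-y_i,-w_i)$ with $i\geq2$. But $Ay\cdot w$ is a combination of terms $y_jw_i$ with $i\neq j$ and $i,j\geq2$, each of which is odd under such a reflection. So the cross terms vanish and $b$ is symmetric, which proves \eqref{Lform}.
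\end{proof}

We next need a global estimate. Some loss in the wells cannot be avoided, because of the weakly damped oscillations. A small exponential weight keeps this loss away from the gates. Fix $\psi\in\mathcal C_c^\infty(\bigcup\Omega_j,[0,1])$, equal to $1$ near the local minima.

\begin{prop}\label{hypo}
Let $\delta>0$ be small enough. There is $C_\delta$ such that, for small $h$, each solution $f$ and each $I$, some $l\in\cK^n$ satisfies
$$[l]^2+\int_I\big\|\e^{-\delta\psi/2h}(f-f_l)\big\|^2\D t\leq C_\delta\int_I\cE(f)\,\D t .$$
\end{prop}

\begin{proof}
Let $W=V+\delta\psi$. For small $\delta$ we have $|\partial_xW|\geq|\partial_xV|/2$. Around each minimum choose a ball $B_j$ on which $\psi=1$ and $V$ oscillates by at most $\delta/2$. Let $l_j$ be given by Lemma \ref{res} on $B_j$. Then
\begin{equation}\label{wells}
\int_I\big\|\1_{B_j}\e^{-\delta\psi/2h}(f-f_l)\big\|^2\D t\leq h^{-C}\e^{-\delta/2h}\int_I\cE(f)\,\D t .
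\end{equation}
Suppose that the estimate fails for this choice of $l$. Then, along a sequence $h\to0$ and after translating time, its left-hand side equals $1$ while $\int_I\cE(f)\to0$. Consider
$$u=h^{d/4}\e^{-W/2h}(f-f_l)$$
as a function of $(t,x/\sqrt h,w)$. The fields $Y_0=\partial_xV/\sqrt h$ and $Y_1=\partial_xW/(2\sqrt h)$ are uniformly Lipschitz in these variables, $|Y_0|\leq4|Y_1|$, and
$$\Pi_3\cT u=-h^{d/4}\e^{-W/2h}(\Pi_3Qf+Xf_l).$$
By \eqref{mom} and \eqref{Xf}, $\Pi_3\cT u$ is bounded and $u^\perp\to0$. The set $\{|Y_1|\leq2M\}$ lies within a distance $CM$ of the rescaled critical points. Near the minima, $u\to0$ by \eqref{wells}.

Let $\s$ be another critical point. By Lemma \ref{far} ii), a subsequence of $Z_\s^{1/2}(f-f_l)$ converges, locally in $y=(x-\s)/\sqrt h$, to a macroscopic function $U_0$. It belongs to $L^2(\D t\,\cM_\s)$ by Fatou's lemma. If $\s$ is a gate we may assume that $Z_\s^{1/2}\Delta_\s l\to\kappa$; otherwise we set $\kappa=0$. By \eqref{Xf}, $Z_\s^{1/2}Xf_l$ converges locally to $X_\s(\vartheta(y_1)\kappa)$. Passing to the limit in \eqref{mom} gives
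$$(\partial_t+X_\s)\big(U_0+\vartheta(y_1)\kappa\big)=0 .$$
Lemma \ref{liou} yields $U_0=\kappa=0$. Therefore $[l]\to0$, and Lemma \ref{far} i) gives $\limsup\|u\|\leq C/M$ for every large $M$. This contradicts $[l]^2+\|u\|^2=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quasi} in case \emph{(U)}]
It is enough to get the bounds with $C\eps$ in place of $\eps$. By Lemma \ref{dense}, there is a linear map $\kappa\mapsto\varphi_{\s,\kappa}$ from $\cK_\s$ to $\mathcal C_c^\infty(\R^{2d})$, independent of $h$, with
$$\|\varphi_{\s,\kappa}-(P_\s^-)^{-1}g_\kappa\|_{\cW_\s}\leq\eps|\kappa|_\cK .$$
We set
$$u_k=f_k+\sum_\s\varphi_{\s,\Delta_\s k}\Big(\frac{x-\s}{\sqrt h},w\Big)\in\cW .$$
Then $\|u_k-f_k\|\leq C[k]$, and i) follows from \eqref{small}. By \eqref{Xf} and dominated convergence, uniformly in $k$ and $l$,
\begin{gather*}
\widetilde\cD(l,k)=\sum_\s Z_\s\langle g_{\Delta_\s l},\varphi_{\s,\Delta_\s k}\rangle_{L^2(\cM_\s)}+o(1)[l][k],\\
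\|(-X+Q)u_k\|_{\cH^-}^2=\sum_\s Z_\s\|P_\s^-\varphi_{\s,\Delta_\s k}-g_{\Delta_\s k}\|_{\cH_\s^-}^2+o(1)[k]^2\leq C\eps^2[k]^2 .
\end{gather*}
The first line and \eqref{Lform} give ii).

For iii), cut $\R_+$ into unit intervals $I$ and let $l$ be given on $I$ by Proposition \ref{hypo}. The distribution $(-X+Q)u_k$ vanishes over the reservoirs, and $\psi$ vanishes elsewhere. Therefore
\begin{align*}
\big|\langle P_hf,u_k\rangle-\widetilde\cD(l,k)\big|&=\big|\langle f-f_l,(-X+Q)u_k\rangle\big|\\
&\leq C\eps[k]\big(\|\e^{-\delta\psi/2h}(f-f_l)\|+\cE(f)^{1/2}\big).
\end{align*}
Since $J^*f_l=l$, ii) and \eqref{small} also give
$$|\widetilde\cD(l-J^*f,k)|\leq C\e^{-1/Ch}\e^{\delta/2h}\,\|\e^{-\delta\psi/2h}(f-f_l)\|\,[k].$$
We fix $\delta$, independently of $\eps$, so that the exponential factor tends to $0$. Summing over $I$ with Proposition \ref{hypo} and \eqref{diss} gives iii).
\end{proof}

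\subsection{Solving in case (B)}
Here the dissipation gives almost no control away from the reservoirs. So we make $u_k$ exactly invariant under the flow in that region.

Let $\sigma_0>\mu$ be the lowest height of a gate. Fix $\eta>0$ such that $12\eta\leq\sigma_0-\mu$, the interval $[\mu-\eta,\mu+\eta]$ contains no critical value, and $V>\mu+\eta$ on the balls $B(\s,r)$ around the gates. Let $\Omega_j'\supset\Omega_j$ be the components of $\Omega'=\{V<\mu+\eta\}$. We still have $f_k=k_j$ over $\Omega_j'$. Put
$$a=\1_{\Omega'}\,\varrho_h\,\nu .$$
For $z=(x,v)$, let $j_*(z)$ be the smallest $j$ such that $\sig(x,\m)\leq H(z)$ for some local minimum $\m\in\Omega_j$. This index is invariant under the flow. With $\tau_t(z)=\int_0^ta(\Phi_{t'}z)\,\D t'$, define
$$p_j(z)=\int_0^\infty(\1_{\Omega'_j}a)(\Phi_tz)\,\e^{-\tau_t(z)}\,\D t+\e^{-\tau_\infty(z)}\1_{\{j_*(z)=j\}} .$$
The integral is the probability that a particle starting at $z$ and colliding at rate $a$ has its first collision in $\Omega_j'$. We have $p_j\geq0$, $\sum p_j=1$ and $Xp_j=a(p_j-\1_{\Omega_j'})$. We set
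\begin{equation}\label{uB}
u_k=\sum_jp_jk_j,\qquad\varphi=u_k-f_k,\qquad\text{so that}\qquad Xu_k=a\varphi .
\end{equation}

\begin{lem}\label{phi}
The function $\varphi$ vanishes on $\{H<\sigma_0-Ch\}$, and
$$\|\langle w\rangle\varphi\|\leq h^{-C}[k],\qquad\|a\varphi\|\leq\e^{3\eta/h}[k].$$
\end{lem}

\begin{proof}
We have $\varphi=\sum_{j,\m}p_j\chi_\m(k_j-k_\m)$. If $p_j(z)\neq0$, then $\sig(x,\m')\leq H(z)$ for some local minimum $\m'\in\Omega_j$. With Lemma \ref{cut} c), this gives the pointwise bound
$$|\varphi|\leq\Psi:=\sum_{\m,\m'}\1_{\{H\geq\sig(\m,\m')-Ch\}}|k_\m-k_{\m'}| .$$
By \ref{T2}, $\sig(\m,\m')\geq\sigma_0$ for minima in different reservoirs. By \eqref{chain} and \eqref{tail}, $\|\langle w\rangle^p\Psi\|\leq h^{-C_p}[k]$ for all $p$. This proves the first two claims. It also proves the third on $\{V\geq\mu-\eta\}$, where $\varrho_h\leq\e^{2\eta/h}$.

Now let $x\in\Omega_j$ with $V(x)<\mu-\eta$. There $|\varphi|\leq(1-p_j)\Psi$. If the trajectory never leaves $\Omega'_j$, then $p_j=1$. Otherwise it first crosses the layer $\{\mu-\eta<V<\mu-\eta/2\}$. This takes a time at least $1/(C\langle w\rangle)$, during which $a\geq\e^{\eta/3h}$. So, for every $p$,
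$$1-p_j\leq\exp\Big(-\frac{\e^{\eta/3h}}{C\langle w\rangle}\Big)\leq C_p\langle w\rangle^p\e^{-p\eta/3h}.$$
For large $p$ this compensates for $\sup\varrho_h\leq\e^{C/h}$.
\end{proof}

\begin{lem}\label{beam}
Let $\s$ be a gate and $p_\pm=\sum_{\Omega_j\subset E_\pm(\s)}p_j$. For fixed $(y,w)$ with $\pm(\omega_\s y_1+w_1)>0$, we have $p_\pm(\s+\sqrt hy,\sqrt hw)\to1$.
\end{lem}

\begin{proof}
We treat the sign $+$. Center $x$ at $\s$, let $\omega_i^2$ for $i\geq2$ be the positive eigenvalues of $\Hess_\s V$, and put
$$\xi=\omega_\s x_1+v_1,\qquad\zeta=\big(v_1-\omega_\s x_1,(\omega_ix_i,v_i)_{i\geq2}\big).$$
Along the flow near $(\s,0)$,
$$\dot\xi=\omega_\s\xi+O(\xi^2+|\zeta|^2),\qquad\frac{\D}{\D t}|\zeta|\leq C(\xi^2+|\zeta|^2).$$
Initially $0<\xi_0=O(\sqrt h)$ and $|\zeta_0|\leq M\xi_0$, with $M$ independent of $h$. Take $\xi_*>0$ small, depending on $M$. As long as $\xi\leq\xi_*$ and $|\zeta|\leq(M+1)\xi$, we have $\omega_\s\xi/2\leq\dot\xi\leq2\omega_\s\xi$, and hence $|\zeta|\leq|\zeta_0|+C_M\xi^2<(M+1)\xi$. So the trajectory stays in this cone, over $B(\s,r)$, until it reaches $\xi=\xi_*$ at a time which tends to infinity as $h\to0$.

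Any limit point of its position at that time has a backward orbit which stays in the cone and tends exponentially to $(\s,0)$. It therefore lies on the separatrix that leaves towards $E_+(\s)$. This separatrix stays over $\overline{E_+(\s)}$, since it can reach the level $V(\s)$ only with zero velocity, after which it retraces its path.

By Hypothesis \ref{hB} c) and continuity of the flow, our trajectory follows the separatrix until it has spent a fixed time in a compact subset of $\{V<\mu\}$. At that moment $\tau_t\to\infty$. Each $\overline{\Omega_j'}$ is either contained in $E_+(\s)$ or disjoint from its closure. So up to that moment the trajectory meets only the sets $\Omega_j'\subset E_+(\s)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quasi} in case \emph{(B)}]
Item i) follows from Lemma \ref{phi} and \eqref{small}.

ii) Let $\delta>0$ be smaller than all gaps between distinct critical values. By \eqref{Xf}, \eqref{tail} and Lemma \ref{phi},
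$$\widetilde\cD(l,k)=\langle Xf_l,\varphi\rangle=\sum_\s\big\langle\1_{\{H<V(\s)+\delta\}}g_{\s,l},\varphi\big\rangle+o(1)[l][k].$$
Consider the term of a gate $\s$. On its domain of integration, $p_j\neq0$ implies $\sig(\m,\m_\pm(\s))\leq V(\s)$ for some $\m\in\Omega_j$. By \ref{T2}, $k_j-k_{\m_\pm(\s)}$ is then a sum of differences $\pm(k_{\m_+(\s')}-k_{\m_-(\s')})$ over gates with $V(\s')\leq V(\s)$. If $\Omega_j\subset E_\pm(\s)$, only gates with $V(\s')<V(\s)$ are needed. Each difference is bounded by $CZ_\s^{-1/2}[k]\langle(y,w)\rangle^2$, with an extra factor $\e^{-1/Ch}$ when $V(\s')<V(\s)$. With Lemma \ref{beam}, we get
$$\big|\varphi-\big(\1_{\{\omega_\s y_1+w_1>0\}}-\vartheta(y_1)\big)\Delta_\s k\big|\leq\eps_h(y,w)\,Z_\s^{-1/2}[k]\,\langle(y,w)\rangle^2,$$
where $\eps_h$ is bounded, independent of $k$, and tends to $0$ almost everywhere. By dominated convergence, up to $o(1)[l][k]$ the term of $\s$ equals
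$$Z_\s\int\vartheta'(y_1)\,w_1\,\big(\1_{\{\omega_\s y_1+w_1>0\}}-\vartheta(y_1)\big)\,\Delta_\s l\,\Delta_\s k\,\cM_\s\,\D y\,\D w .$$
The part containing $\vartheta\vartheta'$ is odd in $w_1$ and vanishes. The density $\1_{\{\omega_\s y_1+w_1>0\}}\Delta_\s l\,\Delta_\s k\,\cM_\s$ is invariant under the flow of $X_\s$, so its flux through $\{y_1=c\}$ does not depend on $c$. For $c=0$ this flux is $L_\s(\Delta_\s l,\Delta_\s k)$. Since $\int\vartheta'=1$, ii) follows.

iii) The operator $X$ is skew-adjoint, so \eqref{uB} and ii) give
\begin{equation}\label{absorb}
\widetilde\cD(l,k)=-\langle f_l,a\varphi\rangle,\qquad\langle a\varphi,\varphi\rangle=\langle Xu_k,u_k-f_k\rangle=\widetilde\cD(k,k)\leq C[k]^2 .
\end{equation}
Since $\mathcal C_c^\infty$ is a core for $P_h$, we have $\langle P_hf,u_k\rangle=-\langle f,a\varphi\rangle+\langle f^\perp,\varrho_hQ\varphi\rangle$. Over $\Omega'$ we have $\varrho_hQ=a-\varrho_hK$. Hence, with $l=J^*f(t)$,
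\begin{equation}\label{three}
\langle P_hf,u_k\rangle-\widetilde\cD(l,k)=\cE\big(f,(1-\1_{\Omega'})\varphi\big)-\langle f^\perp,\1_{\Omega'}\varrho_hK\varphi\rangle-\langle\Pi f-f_l,a\varphi\rangle .
\end{equation}
We estimate the three terms in turn.

Outside $\Omega'$ we have $\varrho_h\leq\e^{-\eta/2h}$. By Lemma \ref{phi}, the first term is at most $h^{-C}\e^{-\eta/4h}\cE(f)^{1/2}[k]$.

Over $\Omega'$, the function $\varphi$ is supported in $\{|w|\geq h^{-1/2}/C\}$. Since $K$ is compact, $\|K\1_{\{|w|\geq h^{-1/2}/C\}}\|\to0$. By \eqref{absorb}, the second term is bounded by
$$o(1)\,\cE(f)^{1/2}\langle a\varphi,\varphi\rangle^{1/2}=o(1)\,\cE(f)^{1/2}[k].$$
In view of \eqref{diss}, these two terms have the required form.

For the third term, we apply Lemma \ref{res} on $I\times\Omega_j'$ and get some $\kappa\in\cK$. The difference $l_j(t)-\kappa$ is the orthogonal projection of $f(t)-\kappa$ on $\cK$ in $L^2(\Omega_j\times\R^d,\cM)$. So \eqref{lap} gives $|l_j(t)-\kappa|_\cK^2\leq h^{-C}\int_{\Omega_j}|f-\kappa|_\gamma^2\D x$. On $\Omega'$ we also have
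$$1+\varrho_h^2\leq2\e^{4\eta/h}\varrho_h^2=2\e^{(\mu_h+4\eta)/h}\varrho_h\e^{-V/h}.$$
Summing over $I$ and using \eqref{diss}, we obtain
$$\int_0^\infty\int_{\Omega'}|\Pi f-f_{l(t)}|_\gamma^2\,\D x\,\D t\leq\e^{(\mu+5\eta)/h}\|f_0\|^2 .$$
For $x\in\Omega'$ and a macroscopic $U$, the Gaussian tail estimate gives
$$\e^{-V(x)/h}\int_{\{H\geq\sigma_0-Ch\}}U^2\,\D\gamma\leq h^{-C}\e^{-\sigma_0/h}|U|_\gamma^2 .$$
By Lemma \ref{phi} and the Cauchy--Schwarz inequality, the third term of \eqref{three} is thus bounded by $e(t)[k]$ with
$$\|e\|^2_{L^2(\R_+)}\leq h^{-C}\e^{(\mu+11\eta-\sigma_0)/h}\|f_0\|^2\leq h^{-C}\e^{-\eta/h}\|f_0\|^2 .$$
This proves iii).
\end{proof}

\section{Computation of the small eigenvalues}\label{svp}

The forms $L_\s$ are positive definite, so $[k]$ is comparable to $\|\cL_h^{1/2}k\|$. By \eqref{small}, $\|\cL_h\|\leq\e^{-1/Ch}$. By \ref{T2}, the kernel of $\cL_h$ is the diagonal of $\cK^n$.

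\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps>0$ be small and let $f$ be a solution with $\|f_0\|=1$. Put $l(t)=J^*f(t)$, and define $\tilde l(t)\in\cK^n$ by $\langle\tilde l(t),k\rangle=\langle f(t),u_k\rangle$. Let $\widetilde\cL$ be the operator of the form $\widetilde\cD$. The three items of Proposition \ref{quasi} read
\begin{gather*}
\|\tilde l(t)-l(t)\|\leq\eps,\qquad\widetilde\cL=\cL_h^{1/2}(1+B)\cL_h^{1/2}\ \text{ with }\ \|B\|\leq C\eps,\\
\tilde l\,'=-\widetilde\cL\,l+\cL_h^{1/2}e\ \text{ with }\ \|e\|_{L^2(\R_+;\cK^n)}\leq C\eps .
\end{gather*}
Lemma \ref{ode} gives $\|l(t)-\e^{-t\cL_h}l(0)\|\leq C\eps$ for all $t\geq0$. As $D(P_h)$ is dense, the first term in the Theorem tends to $0$.

For the second term, take adjoints and conjugate by $R$. We have $RP_h^*R=P_h$, and $R$ commutes with $J$. It also commutes with $\cL_h$, because the even and odd parts of $\cK_\s$ are $L_\s$-orthogonal.
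\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
Let $T=\e^{\delta/h}$ and let $f$ be a solution with $\|f_0\|=1$. Proposition \ref{hypo}, applied with $\delta/2$, and \eqref{diss} give
$$\int_0^\infty\min_k\|f(t)-f_k\|^2\,\D t\leq CT^{1/2}.$$
So for $t\geq T$ there are $t'\in[t-T,t]$ and $k$ such that $\|f(t')-f_k\|\leq CT^{-1/4}$. In particular $\|k\|\leq2$. By Lemma \ref{crude},
$$\|\e^{-(t-t')P_h}f_k-f_k\|\leq T\|Xf_k\|\leq CT\e^{-1/Ch},$$
which tends to $0$ if $\delta$ is small. Hence $f(t)=Jk+o(1)$. This means that $(1-JJ^*)\e^{-tP_h}=o(1)$ uniformly for $t\geq T$, and Theorem \ref{main} then gives \eqref{full}.

Since $T\|\cL_h\|\to0$, we get $\e^{-TP_h}=JJ^*+o(1)$, where $JJ^*$ is an orthogonal projection of rank $N$. The Riesz projection
$$\Pi_0=\frac1{2\mathrm i\pi}\int_{|z-1|=1/2}(z-\e^{-TP_h})^{-1}\D z=JJ^*+o(1)$$
has rank $N$ and commutes with the semigroup. On its kernel $\|\e^{-TP_h}\|\leq\e^{-2}$, so $P_h$ has no spectrum there in $\{\mathrm{Re}\,z\leq1/T\}$.

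It remains to study $P_h$ on $\mathrm{Ran}\,\Pi_0$. The map $\Pi_0J=J+o(1)$ identifies this space with $\cK^n$ and $P_h$ with an operator $M_h$. Let $z_1,\dots,z_N$ be its eigenvalues, ordered by modulus. Theorem \ref{main} gives $\sup_{t\geq0}\|\e^{-tM_h}-\e^{-t\cL_h}\|\to0$. Integrating against $\lambda\e^{-\lambda t}\D t$, we get
\begin{equation}\label{resol}
\sup_{\lambda>0}\big\|(1+M_h/\lambda)^{-1}-(1+\cL_h/\lambda)^{-1}\big\|\to0 .
\end{equation}
If $i\leq\dim\cK$, then $z_i=\lambda_i=0$, because $\cK\subset\mathrm{Ker}\,P_h$. Otherwise take $\lambda=\lambda_i$, and any sequence $h\to0$ along which all the ratios $z_j/\lambda$ and $\lambda_j/\lambda$ converge in the Riemann sphere. By \eqref{resol}, the characteristic polynomials of the two bounded matrices have the same limit. So the two families of limits coincide, with multiplicities. They lie in $[0,\infty]$ and are both ordered by modulus, so they coincide term by term. In particular $z_i/\lambda_i\to1$. This also shows that all the $z_i$ lie in $\{\mathrm{Re}\,z\leq1/T\}$.
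\end{proof}

\begin{proof}[Proof of Theorem \ref{EK}]
Name the sides of each gate so that $\m_+(\s)$ is the higher minimum. As $\sigma$ increases, each gate merges two components of $\{V<\sigma\}$, and $\m_+(\s)$ then ceases to be the lowest point of its component. So $\s\mapsto\m_+(\s)$ is a bijection from the gates to the lowest points of the reservoirs other than the deepest one, say $\Omega_1$.

We take as coordinates on $\cK^n$ the element $k_1$, attached to $\Omega_1$, and the differences $\kappa_\s=k_{\m_+(\s)}-k_{\m_-(\s)}$, attached to the reservoir $\Omega(\s)$ of $\m_+(\s)$. Each $k_j$ is the coordinate attached to $\Omega_j$ plus some coordinates attached to strictly deeper reservoirs. By \eqref{lap},
$$\|k\|^2=\big(1+O(\e^{-1/Ch})\big)\Big(\|\1_{\Omega_1}k_1\|^2+\sum_\s\|\1_{\Omega(\s)}\kappa_\s\|^2\Big).$$
The form $\cD$ is block diagonal in these coordinates. By the min-max principle we may treat each block separately, up to factors $1+o(1)$. Write
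$$\kappa_\s=\alpha+\beta\Big(\frac{H-V(\m)}h-d\Big)+\frac{Ax\cdot v}h .$$
In the harmonic approximation at $\m$, the variable $(H-V(\m))/h$ has mean $d$ and variance $d$. Hence
\begin{gather*}
\|\1_{\Omega(\s)}\kappa_\s\|^2=(1+o(1))\,Z_\m\Big(\alpha^2+d\beta^2+\mathrm{tr}\big(A(\Hess_\m V)^{-1}A^t\big)\Big),\\
\Delta_\s k=\alpha+\beta(S/h-d+H_\s)+Ay\cdot w .
\end{gather*}
Note that $Z_\s/Z_\m=r_\s$. The variable $A$ decouples and gives the eigenvalues $c\,r_\s$. The determinant of $L_\s$ in the basis $(1,H_\s)$ is $G_\s\Theta_\s$. So the block in $(\alpha,\beta)$, divided by $r_\s$, has determinant $G_\s\Theta_\s/d$ and trace
$$G_\s+\frac1dL_\s(S/h-d+H_\s)\sim\frac{G_\s S^2}{d\,h^2}.$$
This gives $\lambda_\s^\pm$. The corresponding eigenvectors tend to the $\beta$ axis and to the $\alpha$ axis, that is, to a change of temperature and to a change of mass.

In case (B), the measure $w_1\cM_\s$ on $\{y_1=0,\,w_1>0\}$ has total mass $\omega_\s/2\pi$. Once it is normalized, $w_1^2/2$ and the $(w_i^2+\omega_i^2y_i^2)/2$, $i\geq2$, are $d$ independent exponential variables of mean $1$. Their sum $H_\s$ has variance $d$, which gives $G_\s$ and $\Theta_\s$.
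\end{proof}

\section{Return to equilibrium and metastability}\label{sral}

\begin{proof}[Proof of Corollary \ref{ral}]
Since $\cK\subset\mathrm{Ker}\,P_h\cap\mathrm{Ker}\,P_h^*$, the function
$$\phi(t)=\|\e^{-tP_h}-\mathbb P\|=\|\e^{-tP_h}(1-\mathbb P)\|$$
is submultiplicative and at most $1$. For $k=(\kappa,\dots,\kappa)$ we have $f_k=\kappa$. So \eqref{small} shows that $\mathbb P=J\pi J^*+o(1)$, where $\pi$ is the orthogonal projection on $\mathrm{Ker}\,\cL_h$. Let $b=\ln(1+\eps)$. By \eqref{full} with $\delta$ small,
$$\phi(b/\lambda^*)\leq\e^{-b}+o(1)\leq\e^{-(1-\eps)b}.$$
Iterating gives the upper bound. For the lower bound, apply the semigroup to an eigenfunction whose eigenvalue is $(1+o(1))\lambda^*$. It exists by Theorem \ref{spec} and is orthogonal to $\cK$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{meta}]
The assumptions give $\e^{-t\cL_h}=\pi_i+o(1)$. They also give $t\geq\e^{\delta/h}$ for small $\delta$, since $\|\cL_h\|\leq\e^{-1/Ch}$. It remains to apply Theorem \ref{main} and \eqref{full}.
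\end{proof}

\appendix

\section{Proof of Lemma \ref{rigid}}\label{appR}

We first recall a computation from \cite[Section 2]{CDHMMS}, valid for any smooth potential. Let $U=a+b\cdot v+cH$ solve $(\partial_t+X)U=0$ on $I\times\Omega$, with $\Omega$ connected. The terms of degree $3$, $2$ and $1$ in $v$ give in turn $\partial_xc=0$, $\partial_ib_j+\partial_jb_i=-c'\delta_{ij}$ and $\partial_xa=-\partial_tb$. Hence
\begin{equation}\label{class}
c=c(t),\qquad b=-\tfrac12c'x+Ax+b_0(t),\qquad a=\tfrac14c''x^2-b_0'\cdot x+a_0(t),
\end{equation}
where $A$ is skew-symmetric, and is constant because $\partial_tb$ is a gradient. The term of degree $0$ gives, in the sense of distributions in $t$,
\begin{equation}\label{deg0}
c'\big(V+\tfrac12x\cdot\partial_xV\big)-(Ax+b_0)\cdot\partial_xV=-\tfrac14c'''x^2+b_0''\cdot x-a_0' .
\end{equation}

Suppose that $V$ is analytic. Tested against $\phi\in\mathcal C_c^\infty(I)$, the identity \eqref{deg0} extends to $\R^d$. If $\beta=\langle c',\phi\rangle\neq0$, it says that $\beta V+Y\cdot\partial_xV$ is a polynomial of degree at most $2$. Here $Y=(\beta/2-\tilde A)(x-x_0)$ for some point $x_0$ and some skew-symmetric $\tilde A$. For $p\geq3$, the homogeneous Taylor term $V_p$ of $V$ at $x_0$ then satisfies
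$$\beta(1+p/2)V_p=\tilde A(x-x_0)\cdot\partial_xV_p .$$
Multiplying by $V_p$ and integrating over a sphere gives $V_p=0$. So $V$ is quadratic, which contradicts Hypothesis \ref{hV}. Therefore $c'=0$.

Differentiating \eqref{deg0} in $t$ and $x$ now gives $\Hess_xV\langle b_0',\phi\rangle=-\langle b_0',\phi''\rangle$. The space of the vectors $\langle b_0',\phi\rangle$ is thus stable under $\Hess_xV$, whose restriction does not depend on $x$. If there is no harmonic direction, this space is zero and $b_0$ is constant. Then $(Ax+b_0)\cdot\partial_xV=a_0'$ on $\R^d$. The origin is a non degenerate critical point, so $a_0'=0$, $b_0=0$ and $A\in\mathfrak g$. Hence $U\in\cK$.

For smooth $V$, consider the functions
$$V+\tfrac12x\cdot\partial_xV,\qquad\partial_iV,\qquad x_i\partial_jV-x_j\partial_iV\quad(i<j).$$
If their $4$-jets at a minimum $\m\in\Omega$ are linearly independent modulo polynomials of degree at most $2$, then \eqref{deg0} forces $c'$, $A$, $b_0$ and $a_0'$ to vanish, so $U\in\cK$. This independence fails only on an algebraic set of $5$-jets of $V$. That set is proper, since it does not contain the jet of $|x-\m|^2+\sum_i(x-\m)_i^4$. \qed

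\section{Linear algebra Lemma}

\begin{lem}\label{ode}
Let $\cL\geq0$ be a symmetric operator on a Euclidean space of dimension $N$, and let $\widetilde\cL=\cL^{1/2}(1+B)\cL^{1/2}$ with $\|B\|\leq\eps\leq1/4$. Suppose that
$$\tilde l\,'=-\widetilde\cL\,l+\cL^{1/2}e,\qquad\sup_{t\geq0}\|\tilde l-l\|\leq\eps,\qquad\|e\|_{L^2(\R_+)}\leq\eps,\qquad\|l(0)\|\leq1 .$$
Then $\|l(t)-\e^{-t\cL}l(0)\|\leq C\eps$ for all $t\geq0$, where $C$ depends only on $N$.
\end{lem}

\begin{proof}
The component of $\tilde l$ in $\mathrm{Ker}\,\cL$ is constant and decouples, so we may assume that the eigenvalues $\lambda_i$ of $\cL$ are positive. Outside the discs $\{|z-\lambda_i|<\lambda_i/2\}$, the resolvent $\mathcal R=(\cL-z)^{-1}$ satisfies
$$\|\cL\mathcal R\|\leq2,\qquad\|\mathcal R\|\leq3/|z|,\qquad\|\cL^{1/2}\mathcal R\|^2\leq6/|z| .$$
There $\widetilde\cL-z$ is invertible and
$$(\widetilde\cL-z)^{-1}-\mathcal R=-\mathcal R\cL^{1/2}(1+B\cL\mathcal R)^{-1}B\cL^{1/2}\mathcal R$$
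has norm at most $12\eps/|z|$. Cauchy's formula on the boundary of the union of the discs gives
$$\|\e^{-t\widetilde\cL}-\e^{-t\cL}\|\leq C\eps,\qquad\|\widetilde\cL\e^{-t\widetilde\cL}\|\leq C\sum_i\lambda_i\e^{-t\lambda_i/2}.$$
By Duhamel's formula,
$$\tilde l(t)=\e^{-t\widetilde\cL}\tilde l(0)+\int_0^t\widetilde\cL\e^{-(t-t')\widetilde\cL}(\tilde l-l)(t')\,\D t'+g(t),$$
where $g'=-\widetilde\cL g+\cL^{1/2}e$ and $g(0)=0$. The first term is $\e^{-t\cL}l(0)+O(\eps)$ and the second is $O(\eps)$. Finally,
$$\frac12\frac{\D}{\D t}\|g\|^2\leq-\frac34\|\cL^{1/2}g\|^2+\|e\|\,\|\cL^{1/2}g\|\leq\frac13\|e\|^2,$$
so $\|g(t)\|\leq\eps$.
\end{proof}

\end{document}
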